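\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,parskip,algorithm,hyperref}
\usepackage[noend]{algpseudocode}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\md}{\mathrm{mod}_k}
\newcommand{\inter}{\operatorname{int}}
\newcommand{\cmso}{\mathrm{CMSO}_2}

\title{From Sparse to Arbitrary Graphs:\\ Dynamic Planar-$\F$-Deletion in Polylogarithmic Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study Planar-$\F$-Deletion. Here $\F$ is a fixed finite family of graphs with at least one planar member, and the task is to remove as few vertices as possible from a graph $G$ so that no member of $\F$ remains as a minor. Special cases include deletion to outerplanar graphs and to bounded treewidth, pathwidth or treedepth. Static constant-factor approximations are due to Fomin et al.~\cite{FLMS12} (FOCS 2012) and Gupta et al.~\cite{GLLMW19} (SODA 2019).

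In the fully dynamic setting, edges of $G$ are inserted and deleted. Bertram et al.~\cite{BHJK25} recently obtained constant-factor approximations in $O(\log n)$ amortized time, provided that $G$ always excludes a fixed topological minor. They also showed that the decomposition behind their algorithm does not extend to larger subgraph-closed classes. This leaves open whether a constant ratio and polylogarithmic update time can be achieved on arbitrary graphs.

We show that they can, for every such $\F$. If $\F$-minor-free graphs have treewidth at most $k$, our algorithm maintains an explicit $O(k^3)$-approximate solution in $O(\log^3 n)$ worst-case time per update. It is deterministic and makes no assumption on $G$.
\end{abstract}

\section{Introduction}

Many computations are easy on tree-like networks and hard on general ones. Probabilistic inference and constraint solving are two examples. A standard remedy is to find a small set of vertices whose removal leaves a tree-like network, and to treat those vertices separately~\cite{BGNR98}. The size of this set governs the cost of the whole computation. When links appear and disappear, we would like to keep the set small without examining the entire network after each change.

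Formally, let $\F$ be a finite family of nonempty graphs that contains a planar graph. \emph{Planar-$\F$-Deletion} asks for a smallest set $Y\subseteq V(G)$ such that $G-Y$ has no minor in $\F$. We denote its size by $\OPT(G)$. By the grid theorem, $\F$-minor-free graphs have treewidth at most some $k$~\cite{RS86}, and $k$ can be taken polynomial in the size of the planar member~\cite{CC16}. The families $\{K_2\}$ and $\{K_3\}$ give Vertex Cover and Feedback Vertex Set. Other families give deletion to outerplanar graphs, or to any fixed treewidth, pathwidth or treedepth.

Offline, every problem in this family has a constant-factor approximation~\cite{FLMS12,GLLMW19}. In the \emph{fully dynamic} version, $G$ changes by edge insertions and deletions, and there are two goals:
\begin{itemize}
\item keep a solution within a constant factor of the current optimum, and
\item spend polylogarithmic time on each update.
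\end{itemize}

For Vertex Cover both goals were reached long ago~\cite{OR10}. For the family as a whole, the strongest result is that of Bertram, Haun, Jensen and Korhonen~\cite{BHJK25}. It requires the promise that $G$ excludes a fixed topological minor, so it allows only graphs with $O(n)$ edges. Without a promise, we know of no earlier algorithm that reaches both goals even for $\F=\{K_4\}$. In this work we remove the promise for every $\F$.

\paragraph{Overview of Our Algorithm.}
Our starting point is the layered method of Banihashem, Goudarzi, Hajiaghayi, Jabbarzade and Monemizadeh~\cite{BGHJM26} for dynamic submodular maximization over matroids. In that method, each layer faces a pool of candidates. It makes a batch of decisions spread evenly over nearly interchangeable candidates, and the batch is just large enough to eliminate a fixed share of the pool. Because the decisions are spread evenly, they remain good until a noticeable fraction of the pool has been updated. Because they are measured against a reference set that only grows, later layers never revisit them. Updates can therefore wait in buffers.

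In our setting the reference set is a set $X$ of removed vertices. The pool consists of pieces of $G-X$ that have bounded treewidth and meet the rest of the graph in $O(k)$ vertices. Pieces are arranged in groups, which also have $O(k)$ boundary vertices. The cost of the pool is the number of groups plus their total boundary size.

A layer lowers this cost in rounds. Each round first tries to regroup the pool at half the cost, using the greedy algorithm for set cover. Our main lemma says that if this fails, then \emph{every} solution meets an $\Omega(1/k^3)$ fraction of the groups. In that case all groups charge the same amount to each of their boundary vertices, and vertices that exhaust their budgets join $X$. This uniform charge is a deterministic substitute for the uniform sample of~\cite{BGHJM26}. An update spoils only a bounded number of groups, so the charge remains justified for many updates.

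After $O(\log n)$ layers the pool has constant size, and the pieces form a tree decomposition of $G-X$ of bounded width. Dynamic programming then solves the remaining instance exactly. Below, a class is \emph{hereditary} if it is closed under induced subgraphs, and $\cmso$ is counting monadic second-order logic.

\begin{theorem}\label{thm:main}
Let $\F$ be a finite family of nonempty graphs containing a planar graph, and let $k\ge1$ bound the treewidth of $\F$-minor-free graphs. There is a deterministic algorithm that, for an arbitrary fully dynamic graph $G$ on $n$ vertices, maintains an explicit set $Y$ such that $G-Y$ is $\F$-minor-free and $|Y|\le O(k^3)\cdot\OPT(G)$. Initialization on the edgeless graph takes $O(n\log n)$ time. Each update takes $O(\log^3 n)$ time in the worst case and changes $O(k^3)$ vertices of $Y$.

The same holds for vertex deletion to any nonempty hereditary $\cmso$-definable class of treewidth at most $k$.
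\end{theorem}

The constants in $O(k^3)$ are absolute. Those in the running times depend on the class and are very large. The theorem concerns unweighted graphs, and its ratio is weaker than the static $O(\log k)$ of~\cite{GLLMW19}. Update time $\Omega(\log n)$ is necessary for any finite ratio, already for $\F=\{K_3\}$~\cite{PD06,BHJK25}.

We now compare our approach with the closest earlier ones. Bertram et al.~\cite{BHJK25} keep all of $G$ compressed to $O(\OPT)$ pieces with small boundaries. They prove that such a compression is available in a subgraph-closed class only if the class excludes a topological minor. We alternate compression with vertex removal, and allow the intermediate pools to be much larger than $\OPT$. On the sparse classes where it applies, their algorithm has a smaller amortized update time than ours and also maintains a kernel.

Fomin et al.~\cite{FLMS12} alternate compression and removal in the static setting. They show that, after exhaustive compression, a constant fraction of the edges touch every solution. Our Lemma~\ref{lem:key} is a relative of that statement, with three further properties. Its compression step keeps a shallow hierarchy that can be reopened after an update. It tolerates edges that have since been deleted. Finally, its fraction is inverse polynomial in $k$, which we obtain by counting the groups of an approximately optimal cover in place of edges.

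\subsection{Related Work}

Layered sampling for dynamic submodular maximization goes back to Lattanzi et al.~\cite{LMNTZ20} and Monemizadeh~\cite{Mon20}. Bhattacharya, Henzinger and Nanongkai~\cite{BHN19} combine lazy rebuilding with uniformly growing charges for dynamic set cover. Charging vertices in proportion to their degrees is classical for Feedback Vertex Set~\cite{BBF99}. W{\l}odarczyk~\cite{Wlo25} gave a static constant-factor approximation for weighted deletion to bounded treewidth.

Korhonen et al.~\cite{KMNPS23} and Korhonen~\cite{Kor25} maintain tree decompositions when the treewidth of $G$ itself is bounded. We take from~\cite{Kor25} the use of well-linked pieces and the device of attaching loops to vertices. Our Lemmas~\ref{lem:split} and~\ref{lem:torso} are versions of results there, and we include proofs. Dynamic parameterized algorithms, such as those of Alman, Mnich and Vassilevska Williams~\cite{AMW20}, find exact solutions, but their update time grows with the solution size.

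We also use several standard devices. Local search for small-boundary sets, with bundling of sets that have equal boundaries, appears in~\cite{FLMRS15,BHJK25}. Uncrossing a cover into a partition is used in~\cite{ST04}. Background rebuilding is from~\cite{OvL81}, path copying is described in~\cite{DSST89}, and gradual switching between solutions is studied in~\cite{SS21}.

\subsection{Preliminaries}

\paragraph{Treewidth and modulators.}
A tree decomposition of a graph is a tree $T$ with a bag $\beta(t)$ of vertices at each node $t$. Every edge lies in a bag, and the nodes whose bags contain a vertex $v$ form a nonempty subtree $T_v$. The width is the largest bag size minus one. A \emph{$k$-modulator} of $G$ is a set $O$ such that $G-O$ has treewidth at most $k$. We write $\md(G)$ for the smallest size of one.

\paragraph{Dynamic model.}
The vertex set $V$ is fixed, with $|V|=n\ge2$. The graph $G_0$ is edgeless, and $G_t$ is the simple graph after $t$ updates. Updates may depend on earlier outputs. We use the word RAM, with words that can hold a vertex or a memory address. In running times, $k$ and the target class are constants.

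\paragraph{Atoms and boundaries.}
A graph has one \emph{atom} $\{u,v\}$ for each edge $uv$, and two distinct atoms $\{v\}$ for each vertex $v$. One of these two loops is the \emph{anchor} of $v$. For a set $A$ of atoms, let $V(A)$ be their union. Relative to a current set $X\subseteq V$, we use the following notation.
\begin{itemize}
\item The \emph{boundary} $\partial A$ consists of the vertices outside $X$ that lie both in an atom of $A$ and in an atom not in $A$. We put $\lambda(A)=|\partial A|$.
\item The \emph{interior} of $A$ is $\inter A=V(A)\setminus(X\cup\partial A)$.
\item The graph $G_A$ has vertex set $V(A)\setminus X$. Its edges are the edge atoms of $A$ that avoid $X$.
\end{itemize}
Because each vertex has two loops, a single atom has no interior vertices. The function $\lambda$ is a hypergraph cut function, so it is symmetric and submodular. Hence
\begin{align}
\lambda(A\cup A')+\lambda(A\cap A')&\le\lambda(A)+\lambda(A'),\label{eq:sub}\\
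\lambda(A\setminus A')+\lambda(A'\setminus A)&\le\lambda(A)+\lambda(A').\label{eq:posi}
\end{align}
A set $A$ is \emph{well-linked} if it has no partition into two sets $A_1,A_2$ with $\lambda(A_1)<\lambda(A)$ and $\lambda(A_2)<\lambda(A)$. Single atoms are well-linked.

\paragraph{Known results.}
We use the following two facts.

\begin{fact}[\cite{Chv79}]\label{fact:greedy}
For weighted set cover with sets of size at most $s$, the greedy algorithm returns a cover whose cost is at most $1+\ln s$ times the optimum.
\end{fact}

\begin{fact}[\cite{Cou90,ALS91,BPT92}]\label{fact:types}
Fix an integer $p$ and a $\cmso$ formula $\varphi(Z)$ with one free vertex-set variable. Consider triples $(H,S,Z)$, where $H$ is a graph, $S$ is a tuple of at most $p$ distinct vertices called terminals, and $Z\subseteq V(H)$. Each triple can be assigned one of finitely many types so that the following hold.
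\begin{enumerate}
\item The type determines which terminals lie in $Z$ and whether $\varphi(Z)$ holds in $H$.
\item Suppose a triple is obtained by reordering or dropping terminals of another triple, or as the union of two edge-disjoint triples that share only terminals and agree on $Z$ there. Then its type is computable from the types of the operands and the way their terminals are matched.
\end{enumerate}
\end{fact}

\paragraph{Parameters.}
Throughout,
\[
b=3(k+1),\quad B=3b,\quad N=2^{B},\quad D=2^{4B},\quad \alpha=200B^3,\quad L=\lceil2\log_2 n\rceil .
\]
We also fix integers $h$ and $\mu$ with
\[
\mu=21(B+1)Dh,\qquad h\ge5\alpha\bigl(L+\ln(3\mu)\bigr).
\]
A sufficiently large constant multiple of $L$ serves as $h$. Thus $h,\mu=O(\log n)$. Note that $\mu\ge12\alpha$ and $1+\ln(2D)\le3B$.

\section{Algorithms}

This section describes how we maintain $X$ and a decomposition of $G-X$. The explicit solution is derived from them in Section~\ref{sec:solution}.

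\paragraph{States.}
A \emph{state} for a graph consists of a set $X\subseteq V$, an integer \emph{budget} $r(v)\ge0$ for each vertex, a rooted forest whose leaves are the atoms, and a partition of the roots into \emph{groups}. The vertices of the forest are called \emph{pieces}, and we identify a piece with the set of atoms below it. The roots form the \emph{pool}, whose size we denote by $M$. For a set $R$ of pool pieces, $|R|$ counts pieces, while $V(R)$, $\partial R$ and $\lambda(R)$ refer to the union of their atoms. A state is \emph{valid} if
\begin{itemize}
\item every piece $A$ is well-linked, has $\lambda(A)\le B$, and has at most $2D$ children, and
\item every group $Q$ has $|Q|\le N$ and $\lambda(Q)\le B$.
\end{itemize}
The \emph{cost} of a set $R$ of pool pieces is $1+\lambda(R)$. The cost $\Phi$ of a state is the total cost of its groups. In a valid state, $M\le N\Phi$. We write $\deg(v)$ for the number of groups with $v$ on their boundary.

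In the \emph{trivial state}, $X$ is empty, all budgets equal $h$, and each atom is a root and forms its own group. This state is valid and has cost at most $4n^2\le\mu2^L$.

\paragraph{Candidate sets.}
A vertex is \emph{heavy} if it lies on the boundary of more than $D$ pool pieces, and \emph{light} otherwise. Two pool pieces are \emph{adjacent} if their boundaries share a light vertex. The components of this adjacency graph are called \emph{islands}. The boundary of an island contains only heavy vertices. An island $I$ is \emph{small} if $|I|\le D$ and $\lambda(I)\le B$.

For each set $S$ that is the boundary of a small island, we list the small islands with boundary $S$. We cut this list into consecutive \emph{bundles}, closing a bundle as soon as it has at least $D$ pieces. The boundary of each such bundle is contained in $S$. The \emph{candidates} are
\begin{enumerate}
\item the current groups,
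\item the bundles, and
\item all sets $R$ with $|R|\le D$ and $\lambda(R)\le B$ that are connected in the adjacency graph.
\end{enumerate}
Every candidate has at most $2D$ pieces and costs at most $B+1$.

\paragraph{Regrouping and charging (\textsc{Round}).}
A round covers the pool greedily by candidates. If the cover is cheap, it is turned into a new grouping. Otherwise, each group charges an amount $\delta$ to each of its boundary vertices. We choose $\delta$ just large enough for the removal of exhausted vertices to lower the cost by $\Phi/(4\alpha)$.

\begin{algorithm}[H]
\caption{One Round}
\begin{algorithmic}[1]
\Procedure{Round}{}
\State $\mathcal C\gets$ the greedy weighted cover of the pool by candidates
\State \textbf{if} $\mathcal C$ has total cost at most $\Phi/2$ \textbf{then} \Call{Regroup}{$\mathcal C$} \textbf{else} \textsc{Charge}
\EndProcedure
\Procedure{Regroup}{$\mathcal C$}
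\State $\mathcal P\gets\emptyset$; discard the current groups
\For{$R\in\mathcal C$}
\While{$R$ shares a piece with some $R'\in\mathcal P$}
\State \textbf{if} $\lambda(R\setminus R')\le\lambda(R)$ \textbf{then} $R\gets R\setminus R'$ \textbf{else} $R'\gets R'\setminus R$
\EndWhile
\State add $R$ to $\mathcal P$
\EndFor
\For{each nonempty $R\in\mathcal P$}
\State split $R$ into parts with well-linked unions, using Lemma~\ref{lem:split}
\State give each part with at least two pieces a new parent piece
\State let the roots obtained from $R$ form one group
\EndFor
\EndProcedure
\Procedure{Charge}{}
\State sort the vertices with $\deg(v)>0$ as $v_1,v_2,\dots$ by nondecreasing $r(v)/\deg(v)$
\State $p\gets$ the least index with $\sum_{i\le p}\deg(v_i)\ge\Phi/(4\alpha)$; \quad $\delta\gets r(v_p)/\deg(v_p)$
\State for $i>p$, subtract $\lfloor\delta\deg(v_i)\rfloor$ from $r(v_i)$
\State for $i\le p$, set $r(v_i)\gets0$ and add $v_i$ to $X$
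\EndProcedure
\end{algorithmic}
\end{algorithm}

\paragraph{Applying an update (\textsc{Open}).}
Suppose the edge $uv$ is inserted or deleted. Call a piece \emph{touched} if it contains the anchor of $u$, the anchor of $v$, or the atom $\{u,v\}$. The procedure $\textsc{Open}(uv)$ dissolves each group that has a touched piece, and removes all touched non-leaf pieces from the forest. It then adds or removes the leaf $\{u,v\}$. Each root that now belongs to no group becomes a group of its own. The set $X$ and the budgets do not change.

\paragraph{Layered dynamic structure.}
There are layers $L-1,\dots,1,0$. Layer $j\ge1$ has capacity $c_j=\mu2^j$, and layer $0$ has capacity $c_0=4\alpha$. A state for $G_s$ has \emph{timestamp} $s$. Every $2^j$ updates, layer $j$ copies a state from layer $j+1$, applies the buffered updates, and runs rounds until the cost is within its capacity. For $j\ge1$ this work is done in the background, and the result is \emph{published} $2^j$ updates later. States are stored persistently, so copying takes constant time and leaves the original intact.

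\begin{algorithm}[H]
\caption{Main Algorithm}
\begin{algorithmic}[1]
\Procedure{Build}{$j,s$}
\State \textbf{if} $j=L-1$ \textbf{then} copy the trivial state of $G_s$
\State \textbf{else} copy the newest published state of layer $j+1$
\State apply \textsc{Open} for each update after the timestamp of the copy, up to update $s$
\State \textbf{while} $\Phi>c_j$ \textbf{do} \textsc{Round}
\EndProcedure
\Procedure{Init}{}
\State \textbf{for} $j\gets L-1$ down to $0$ \textbf{do} run \Call{Build}{$j,0$} and publish the result
\EndProcedure
\Procedure{Update}{$t$}
\State log update $t$ and apply it to the trivial state
\For{$j\gets L-1$ down to $1$}
\If{$2^j$ divides $t$}
\State publish the result of the previous background build of layer $j$, if any
\State start \Call{Build}{$j,t$}, spreading its work over updates $t,\dots,t+2^j-1$
\EndIf
\State do this update's share of the background work of layer $j$
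\EndFor
\State run \Call{Build}{$0,t$} to completion
\EndProcedure
\end{algorithmic}
\end{algorithm}

The result of $\textsc{Build}(0,t)$ is the \emph{output state} at time $t$. We join its forest into a tree by placing one extra root above its pool.

\section{Analysis}

Fix a time $t$. The output state was obtained from a trivial state through one build in each layer. We call this sequence of operations its \emph{history}, and we let $s_j$ be the timestamp of the build in layer $j$. In particular, $s_0=t$.

\subsection{Invariants of the Data Structure}

We begin with the splitting step of \textsc{Regroup}. Its proof is in the appendix.

\begin{lemma}\label{lem:split}
Let $R$ be a set of disjoint well-linked pieces. Then $R$ can be partitioned into at most $2^{\lambda(R)}$ parts, each of which has a well-linked union with at most $\lambda(R)$ boundary vertices. If $|R|\le2D$ and $\lambda$ is known on the subsets of $R$, the partition can be found in constant time.
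\end{lemma}

The next lemma shows that growing $X$ never invalidates an earlier piece, and that an update does limited damage.

\begin{lemma}\label{lem:valid}
The procedures \textsc{Regroup}, \textsc{Charge} and \textsc{Open} preserve validity, and the interior of a piece does not change while the piece exists. If the forest has height at most $h$, then \textsc{Open} raises $\Phi$ by at most $\mu/3$.
\end{lemma}

\begin{proof}
In \textsc{Regroup}, inequality~\eqref{eq:posi} shows that no replacement increases $\lambda$ of the replaced set. The union of the sets is preserved. So the nonempty members of $\mathcal P$ partition the pool into sets with at most $2D$ pieces and $\lambda\le B$. Lemma~\ref{lem:split} then gives validity. Old pieces are unchanged.

In \textsc{Charge}, a vertex $v$ added to $X$ lies in two different pool pieces, so it is interior to no piece. If a piece $A$ has $v\in V(A)$, then $\lambda(A)$ drops by exactly one, and $\lambda$ drops by at most one on each subset of $A$. If $v\notin V(A)$, these values do not change. In both cases $A$ remains well-linked. No boundary grows.

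In $\textsc{Open}(uv)$, consider a set $C$ of atoms that contains neither of the two anchors nor the atom $\{u,v\}$. Both before and after the update, a vertex $w\in\{u,v\}$ lies in $\partial C$ exactly when $w\in V(C)\setminus X$. The atoms containing any other vertex are unchanged. Hence $\partial C$ is unchanged. This applies to surviving groups and to all subsets of untouched pieces. The only other remaining pieces are leaves, which are always valid and have empty interior.

Finally, \textsc{Open} dissolves at most three groups and removes at most $3h$ non-leaf pieces. It thus creates at most $3N+6Dh+1\le7Dh$ groups, each of cost at most $B+1$.
\end{proof}

Every round makes progress, whatever the graph looks like.

\begin{lemma}\label{lem:progress}
On a valid state with $\Phi>4\alpha$, a round is well defined and lowers $\Phi$ by at least $\Phi/(4\alpha)$.
\end{lemma}

\begin{proof}
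After \textsc{Regroup}, the cost is at most that of $\mathcal C$, which is at most $\Phi/2$. In \textsc{Charge}, the cost drops by $\sum_{i\le p}\deg(v_i)$. It remains to show that the index $p$ exists.

Let $\sigma=\sum_v\deg(v)$, and suppose $\sigma<\Phi/(4\alpha)$. The groups with nonempty boundary have total cost at most $2\sigma$. A group with empty boundary contains no heavy vertex, since it has at most $N\le D$ pieces. It is therefore a union of small islands with empty boundary. All such islands are covered by at most $1+M/D$ bundles of cost one. By Fact~\ref{fact:greedy}, the greedy cover costs at most
\[
3B\Bigl(2\sigma+1+\frac{N\Phi}{D}\Bigr)\le3B\Bigl(\frac{3}{4\alpha}+2^{-3B}\Bigr)\Phi\le\frac\Phi2 .
\]
So \textsc{Charge} would not have been called.
\end{proof}

We can now bound the length of a history and the age of its layers.

\begin{lemma}\label{lem:history}
The history of the output state has the following properties.
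\begin{enumerate}
\item In layer $j$, at most $3\cdot2^j$ updates are applied. They raise the cost by at most $\mu2^j$, to at most $3\mu2^j$.
\item Each layer $j\ge1$ runs at most $5\alpha$ rounds. There are at most $h$ rounds in total, and the forest always has height at most $h$.
\item Every round in layer $j$ starts with $\Phi\ge4\alpha(t-s_j+1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Layer $L-1$ applies no updates. Let $j<L-1$. When $\textsc{Build}(j,s_j)$ starts, the newest published state of layer $j+1$ has timestamp
\[
s_{j+1}=\max\bigl\{0,\;2^{j+1}(\lfloor s_j/2^{j+1}\rfloor-1)\bigr\}.
\]
Since $2^j$ divides $s_j$, we get $s_j-s_{j+1}\le3\cdot2^j$.

We prove the remaining claims in the first two items by induction from layer $L-1$ downwards. The state copied by layer $j$ has cost at most $\mu2^{j+1}$. Only rounds increase the height, each by at most one. So the copied forest has height at most $5\alpha L\le h$, and Lemma~\ref{lem:valid} gives the first item. By Lemma~\ref{lem:progress}, a layer $j\ge1$ then needs at most $\lceil4\alpha\ln3\rceil\le5\alpha$ rounds, and layer $0$ needs at most $5\alpha\ln(3\mu)$. The total is at most $h$.

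Summing the timestamp differences gives $t-s_j\le3(2^j-1)$. A round in layer $j\ge1$ has $\Phi>\mu2^j\ge12\alpha2^j$. A round in layer $0$ has $\Phi>4\alpha$ and $s_0=t$. The third item follows in both cases.
\end{proof}

The last lemma of this subsection reads a tree decomposition off the output state.

\begin{lemma}\label{lem:td}
In the output tree, give each leaf its boundary as a bag, and give every other piece the union of the boundaries of its children. This is a tree decomposition of $G_t-X$ with depth at most $h+1$. Its bag sizes and numbers of children are $2^{O(k)}$.
\end{lemma}

\begin{proof}
Each edge of $G_t-X$ lies in the bag of its leaf. A vertex $v\notin X$ lies in the bag of a non-leaf piece exactly when some child contains some but not all of the atoms containing $v$. So the pieces whose bags contain $v$ form the minimal subtree that connects those atoms. The extra root has at most $4\alpha N$ children, every other piece has at most $2D$, and each child contributes at most $B$ vertices.
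\end{proof}

\subsection{Approximation}

We now show that \textsc{Charge} is called only when every modulator meets many groups. We need two auxiliary lemmas, both proved in the appendix. The first explains why pieces are kept well-linked: the bound it gives does not depend on how deeply they are nested.

\begin{lemma}\label{lem:torso}
Let $A_1,\dots,A_m$ be disjoint well-linked sets of atoms with union $A$, and suppose $G_A$ has treewidth at most $k$. Consider the graph on $\bigcup_i\partial A_i$ whose edges make each $\partial A_i$ a clique. It has a tree decomposition with bags of size at most $b$, in which each $\partial A_i$ lies in a bag.
\end{lemma}

\begin{lemma}\label{lem:cut}
Let $T$ be a rooted tree in which each node has at most two children. Suppose its leaves have weights in $[0,1]$ with total $\omega$. We can remove non-leaf nodes so that at most $4\omega+1$ components remain, each of weight at most one and adjacent to at most two removed nodes.
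\end{lemma}

The following is our main lemma. It says that if a few groups account for all of the large treewidth, then the greedy cover is cheap.

\begin{lemma}\label{lem:key}
Suppose a round calls \textsc{Charge} on a valid state of cost $\Phi$. Let $\mathcal B$ be a set of $q$ groups, and let $A$ be the set of atoms outside these groups. If $G_A$ has treewidth at most $k$, then $\Phi\le\alpha(q+1)$.
\end{lemma}

\begin{proof}
We construct a cover of the pool by few candidates. It includes the $q$ groups of $\mathcal B$. Call the other pool pieces \emph{good}. Let $W$ be the union of the boundaries of the groups in $\mathcal B$, so that $|W|\le Bq=3bq$.

\emph{Step 1: clusters.}
Apply Lemma~\ref{lem:torso} to the good pieces. By duplicating bags and adding leaves, we may assume that the resulting tree $T$ is rooted, that each node has at most two children, and that the following leaves exist.
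\begin{itemize}
\item Each good piece has its own leaf, whose bag is the boundary of the piece. This leaf has weight $1/D$.
\item Each $w\in W$ that occurs in a bag has its own leaf with bag $\{w\}$. This leaf has weight $1/b$.
\end{itemize}
All other leaves have weight zero, so the total weight is at most $M/D+3q$. Apply Lemma~\ref{lem:cut}. The good pieces whose leaves lie in one component form a \emph{cluster}. There are at most $4M/D+12q+1$ clusters, each with at most $D$ pieces.

Let $R$ be a cluster and $v\in\partial R$. If $T_v$ is not contained in the component of $R$, then $v$ lies in the bag of an adjacent removed node. There are at most $2b$ such vertices. Otherwise $v$ lies in no other cluster. Then $v\in W$ and the leaf of $v$ is in the component, and there are at most $b$ such vertices. Hence $\lambda(R)\le3b=B$.

\emph{Step 2: fragments.}
Split each cluster $R$ into \emph{fragments}, the components of the adjacency graph restricted to $R$. Let $v$ be a boundary vertex of a fragment. If $v$ is heavy, then $v\in\partial R$ because $|R|\le D$. If $v$ is light, then it lies in no other fragment of $R$, so again $v\in\partial R$. Thus the boundary of each fragment is contained in $\partial R$.

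At most $B$ fragments of $R$ have a light boundary vertex, since no two share one. These fragments are candidates, and we add them to the cover. Every other fragment is a small island. Call such islands \emph{leftover}.

\emph{Step 3: leftover islands.}
Let $H$ be the set of heavy vertices, so that $|H|\le BM/D$. We claim that the leftover islands have at most $1+2^{b+1}|H|$ distinct boundaries.

For a leftover island $I$, let $T_I$ consist of the leaves of its pieces and the subtrees $T_v$ of all light boundary vertices $v$ of its pieces. As $I$ is connected, $T_I$ is a subtree. A light vertex belongs to only one island, so each node of $T$ lies in at most $b+1$ of these subtrees. For $x\in\partial I$, the subtree $T_x$ meets $T_I$. Let $t_x$ be the topmost node of $T_x$.

At most $(b+1)|H|$ leftover islands have $t_x\in T_I$ for some $x\in\partial I$. Consider any other leftover island $I$ with nonempty boundary. When two subtrees of a rooted tree meet, one contains the topmost node of the other. So the topmost node of $T_I$ lies in $T_x$ for every $x\in\partial I$. The nodes $t_x$ are therefore all ancestors of this node, and the bag of the deepest one contains $\partial I$. This leaves at most $2^b|H|$ possibilities for $\partial I$. Adding the empty boundary and using $b+1\le2^b$ proves the claim.

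For each of these boundaries we add all of its bundles to the cover. All but one of the bundles of a given boundary have at least $D$ pieces. So we add at most $1+2^{b+1}BM/D+M/D$ bundles.

\emph{Step 4: counting.}
The pool is now covered, and the number of candidates used is at most
\[
q+B\Bigl(\frac{4M}{D}+12q+1\Bigr)+1+\frac{(2^{b+1}B+1)M}{D}\le13B(q+1)+\frac{2^{b+2}BM}{D}.
\]
Each costs at most $B+1$. The greedy cover costs more than $\Phi/2$, and $M\le N\Phi$. Fact~\ref{fact:greedy} thus gives
\[
\frac\Phi2<39B^2(B+1)(q+1)+3B^2(B+1)\,2^{b+2-3B}\,\Phi .
\]
As $B=3b\ge9$, the last term is at most $\Phi/4$. Therefore $\Phi<156B^2(B+1)(q+1)\le\alpha(q+1)$.
\end{proof}

\subsection{Effect of Buffered Updates on the Approximation}

The charges in the history were computed on older graphs. We compare all of them with one minimum $k$-modulator $O$ of the \emph{current} graph $G_t$. Write $\deg(O)=\sum_{v\in O}\deg(v)$.

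\begin{lemma}\label{lem:spread}
If a call to \textsc{Charge} in the history has $\Phi\ge4\alpha|O|$, then it has $\deg(O)\ge\Phi/(2\alpha)$.
\end{lemma}

\begin{proof}
Suppose the call is made in layer $j$. Let $\mathcal B$ consist of the groups $Q$ such that $V(Q)$ meets $O\setminus X$, or $Q$ contains an edge that is not in $G_t$. The atoms outside $\mathcal B$ define a subgraph of $G_t-O$, so Lemma~\ref{lem:key} applies.

A vertex of $O$ is interior to at most one group, and at most $t-s_j$ edges of $G_{s_j}$ are missing from $G_t$. Hence
\[
\frac\Phi\alpha\le|\mathcal B|+1\le\deg(O)+|O|+(t-s_j+1).
\]
Each of the last two terms is at most $\Phi/(4\alpha)$, by the hypothesis and Lemma~\ref{lem:history}.
\end{proof}

Summing over the history yields the guarantee for $X$.

\begin{theorem}\label{thm:mod}
At every time $t$, the output state satisfies $|X|\le16\alpha\cdot\md(G_t)$.
\end{theorem}

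\begin{proof}
Consider the first call to \textsc{Charge} in the history with $\Phi<4\alpha|O|$. This call and all later ones are \emph{late}, and the preceding ones are \emph{early}. If there is no such call, all calls are early.

We start with the early calls. Say that a vertex \emph{pays} the amount by which its budget drops. In one call, each vertex $v$ pays at most $\delta\deg(v)$, so the total payment is at most $\delta\Phi$. Every vertex other than $v_1,\dots,v_{p-1}$ pays at least $\delta\deg(v)-1$, and $\sum_{i<p}\deg(v_i)<\Phi/(4\alpha)$. By Lemma~\ref{lem:spread}, the vertices of $O$ together pay at least
\[
\delta\Bigl(\deg(O)-\frac{\Phi}{4\alpha}\Bigr)-|O|\ge\frac{\delta\Phi}{4\alpha}-|O| .
\]
There are at most $h$ calls, and the budgets in $O$ initially sum to $h|O|$. So the sum of $\delta\Phi$ over the early calls is at most $8\alpha h|O|$. A vertex that joins $X$ in an early call has paid its whole budget $h$ in early calls. There are thus at most $8\alpha|O|$ such vertices.

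Now suppose that the first late call is made in layer $j$, at cost $\Phi^*<4\alpha|O|$. From then on, each vertex added to $X$ lowers the cost by at least one. The cost rises only when a lower layer applies its updates. If $j=0$ this never happens. If $j\ge1$, the total rise is at most $\sum_{i<j}\mu2^i<\mu2^j<\Phi^*$ by Lemma~\ref{lem:history}. So the late calls add at most $2\Phi^*\le8\alpha|O|$ vertices.
\end{proof}

\subsection{From the Modulator to an Explicit Solution}\label{sec:solution}

Let $\G$ be a nonempty hereditary $\cmso$-definable class of treewidth at most $k$. The class of $\F$-minor-free graphs is an example. A \emph{solution} for $G$ is a set $Z$ with $G-Z\in\G$. Let $\OPT_t$ be the size of a smallest solution for $G_t$, and put $c=16\alpha+1$.

We first attach a dynamic programming table to each piece. The only point needing care is that $X$ may grow after the table is computed.

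\begin{lemma}\label{lem:dp}
With constant extra work per created piece, the output state represents a solution $Z_t$ for $G_t$ with $|Z_t|\le c\cdot\OPT_t$. At any later time, $Z_t$ can be listed with delay $O(\log n)$ per vertex.
\end{lemma}

\begin{proof}
Apply Fact~\ref{fact:types} to the formula expressing $H-Z\in\G$, with $p$ equal to the bound on the bag size in Lemma~\ref{lem:td}. Suppose a piece $A$ is created with boundary $S$. For every $S'\subseteq S$ and every type, we store the minimum of $|Z\setminus S|$ over all $Z$ such that $(G_A-S',\,S\setminus S',\,Z)$ has that type. Terminals are ordered by their names.

By Lemma~\ref{lem:valid}, the only vertices of $G_A$ that can later join $X$ are those of $S$. The table therefore remains usable: we consult it with $S'=S\cap X$, together with any further vertices that the parent's entry omits.

Tables of leaves are computed by brute force. The graph of a non-leaf piece is the edge-disjoint union of the graphs of its constantly many children, and these share only boundary vertices. So each entry is computed in constant time by trying all compatible combinations of entries of the children. The value of a combination is the sum of their values, plus the number of chosen vertices that stop being terminals. With each entry we store a best combination and these vertices.

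The table of the extra root gives a minimum solution $Z'$ for $G_t-X$. Put $Z_t=X\cup Z'$. Since $\G$ is hereditary, $|Z'|\le\OPT_t$. Every solution is a $k$-modulator, so $|X|\le16\alpha\cdot\OPT_t$ by Theorem~\ref{thm:mod}.

To list $Z'$, we follow the stored combinations from the root and skip entries of value zero. The depth is $O(\log n)$, which bounds the delay. The set $X$ is stored in a search tree. Both remain available because states are persistent.
\end{proof}

The sets $Z_t$ and $Z_{t+1}$ may be very different. The next lemma moves between such sets gradually.

\begin{lemma}\label{lem:explicit}
Given the sets $Z_t$, we can maintain an explicit solution $Y$ for $G_t$ with $|Y|\le9c\cdot\OPT_t$. Each update takes $O(\log n)$ additional time and changes at most $24c+1$ vertices of $Y$.
\end{lemma}

\begin{proof}
If update $t$ concerns the pair $uv$, then $G_t-u=G_{t-1}-u$. So adding $u$ to a solution for either graph gives a solution for both. In particular, $|\OPT_t-\OPT_{t-1}|\le1$.

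Start with $Y=Z_0$. At each update, first add an endpoint $u$ of the updated pair to $Y$. Then, if no phase is running, start one. A phase started at time $s$ consists of the following steps.
\begin{enumerate}
\item Add the vertices of $Z_s$ to $Y$ one at a time, and mark them.
\item Go through the vertices that $Y$ had at the start of the phase, and remove the unmarked ones.
\end{enumerate}
Endpoints added at later updates of the phase are also marked. Marks carry the phase number, so they need not be cleared. We perform up to $24c$ steps of the phase per update, beginning at update $s$. At all times $Y$ contains either its initial contents or $Z_s$, together with all endpoints added since. Hence $Y$ is a solution.

We show by induction that $|Y|\le2c\cdot\OPT$ at the end of each phase, as it is at time $0$. At the start of the next phase, $|Y|\le2c\cdot\OPT_s+2c+1$. That phase therefore has $\sigma\le3c\cdot\OPT_s+2c+1$ steps.

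If $\OPT_s=0$, the phase ends within update $s$ and leaves $Y=Z_s=\emptyset$. Otherwise $\sigma\le6c\cdot\OPT_s$, and the phase lasts for $d\le\OPT_s/4$ further updates. Throughout it, $\OPT\ge\frac34\OPT_s$ and $|Y|\le\sigma+d\le9c\cdot\OPT$. At its end, $|Y|\le|Z_s|+d\le(c+\frac14)\OPT_s\le2c\cdot\OPT$.
\end{proof}

\subsection{Update Time}

Each piece is an immutable record holding its children, its boundary at creation, and its table. A state consists of a constant number of balanced search trees. They store $X$, the budgets, the groups, the leaf of each atom, the parent of each piece, and the group of each root. Each tree has size polynomial in $n$. With path copying, an operation takes $O(\log n)$ worst-case time and preserves older versions. The current boundary of a piece is its stored boundary minus $X$, by the proof of Lemma~\ref{lem:valid}.

We first bound the time of the basic operations.

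\begin{lemma}\label{lem:time}
\textsc{Open} takes $O(\log^2n)$ time, a round takes $O(\Phi\log n)$ time, and $\textsc{Build}(j,s)$ takes $O(2^j\log^2n)$ time.
\end{lemma}

\begin{proof}
\textsc{Open} follows at most three leaf-to-root paths and makes $O(h)$ search-tree operations.

A round first lists the $M=O(\Phi)$ pool pieces and their boundaries. By sorting, it counts the pool pieces at each boundary vertex. These counts give $\lambda(R)$ in constant time for any set $R$ of constantly many pool pieces.

The adjacency graph has maximum degree at most $BD$. So each piece lies in constantly many connected sets of size at most $D$, and these can be enumerated in constant time. Bundles are formed by sorting the small islands by boundary. There are thus $O(M)$ candidates, each of constant size, and the greedy algorithm runs in $O(M\log n)$ time with a heap. \textsc{Regroup} makes constantly many operations per set of the cover. \textsc{Charge} sorts and updates $O(M)$ vertices.

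By Lemma~\ref{lem:history}, $\textsc{Build}(j,s)$ makes at most $3\cdot2^j$ calls to \textsc{Open}. Its rounds start at cost at most $3\mu2^j=O(2^j\log n)$. By Lemma~\ref{lem:progress}, their costs decrease geometrically.
\end{proof}

It remains to combine the layers.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:time}, a build of layer $j$ finishes on schedule if it receives $O(\log^2n)$ time in each of its $2^j$ updates. There are $L=O(\log n)$ layers, so an update takes $O(\log^3n)$ time in the worst case. This also covers the work in Lemmas~\ref{lem:dp} and~\ref{lem:explicit}.

During initialization, the cost starts at $O(n)$ and decreases geometrically over all rounds. So initialization takes $O(n\log n)$ time, including the listing of $Z_0$.

By Lemma~\ref{lem:explicit}, the approximation ratio is at most $9(16\alpha+1)$, and each update changes at most $24(16\alpha+1)+1$ vertices. Both bounds are $O(k^3)$, since $\alpha=200\cdot9^3(k+1)^3$.
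\end{proof}

\appendix
\section{Omitted Proofs}

\begin{proof}[Proof of Lemma~\ref{lem:split}]
Start with the single part $R$. As long as the pieces of some part can be divided into two sets that both have smaller $\lambda$ than the part, divide it in this way. The sum of $2^\lambda$ over the parts never increases. So we end with at most $2^{\lambda(R)}$ parts, each with $\lambda\le\lambda(R)$. For $|R|\le2D$, exhaustive search takes constant time.

Let $U$ be the union of a final part, and suppose $U$ is not well-linked. Choose a partition $(U_1,U_2)$ of its atoms with $\lambda(U_1),\lambda(U_2)<\lambda(U)$ that splits as few pieces of the part as possible. Since the part is final, some piece $A$ is split. As $A$ is well-linked, we may assume $\lambda(A\cap U_1)\ge\lambda(A)$.

Inequality~\eqref{eq:sub} gives $\lambda(U_1\cup A)\le\lambda(U_1)$. Since $A\setminus U_2=A\cap U_1$, inequality~\eqref{eq:posi} gives $\lambda(U_2\setminus A)\le\lambda(U_2)$. So $(U_1\cup A,\,U_2\setminus A)$ is another such partition, and it splits fewer pieces. This is a contradiction.
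\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:torso}]
Take a tree decomposition $(T,\beta)$ of $G_A$ with bags of size at most $k+1$ and maximum degree at most three. For an edge $tt'$ of $T$, let $f_i(t,t')$ count the vertices of $\partial A_i$ that occur only in bags on the side of $t'$. We first show that
\begin{equation}\label{eq:far}
\min\{f_i(t,t'),\,f_i(t',t)\}\le z,\qquad\text{where } z=|\beta(t)\cap\beta(t')\cap\inter A_i| .
\end{equation}
Each atom of $A_i$, with $X$ removed, lies in a bag. Assign it to the side of one such bag. This partitions $A_i$ into a set $C$ on the side of $t$ and a set $C'$ on the side of $t'$. A vertex of $\partial C$ either belongs to $\partial A_i$ and occurs on the side of $t$, or belongs to $\inter A_i$ and occurs on both sides. Hence $\lambda(C)\le\lambda(A_i)-f_i(t,t')+z$. Symmetrically, $\lambda(C')\le\lambda(A_i)-f_i(t',t)+z$. One of $\lambda(C),\lambda(C')$ is at least $\lambda(A_i)$, which proves~\eqref{eq:far}.

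For each $i$, direct the edge $tt'$ towards $t'$ if $f_i(t,t')>f_i(t',t)$, and leave ties undirected. Let $t_i$ be a node with no outgoing edge. Suppose $tt'$ leads away from $t_i$, and let $t_it''$ be the first edge of the path from $t_i$ to $t'$. Then
\[
f_i(t,t')\le f_i(t_i,t'')\le f_i(t'',t_i)\le f_i(t',t).
\]
So the bound~\eqref{eq:far} applies to $f_i(t,t')$.

Let $S=\bigcup_i\partial A_i$, and restrict all bags to $S$. Then, for each $i$ and each $v\in\partial A_i$, add $v$ to the bags on the shortest path from $t_i$ to the original subtree $T_v$. The nodes containing each vertex remain connected, and the bag of $t_i$ now contains $\partial A_i$.

A vertex newly added to the bag of $t$ on behalf of $A_i$ is counted by $f_i(t,t')$ for an edge $tt'$ leading away from $t_i$. There are at most three such edges, so at most $3|\beta(t)\cap\inter A_i|$ vertices are added on behalf of $A_i$. The interiors of the sets $A_i$ are disjoint from each other and from $S$. The new bag therefore has size at most $|\beta(t)\cap S|+3|\beta(t)\setminus S|\le3(k+1)=b$.
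\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cut}]
While the remaining weight exceeds one, mark a deepest node whose subtree has remaining weight more than one, and set the weights in that subtree to zero. This marks at most $\omega$ nodes, none of them a leaf. When a node is marked, the subtree of each of its children has remaining weight at most one. So after the marked nodes are removed, every component has original weight at most one.

Now close the marked set under lowest common ancestors. This at most doubles its size and adds no leaves. Remove all marked nodes. The top of each component is the root or a child of a marked node, so there are at most $4\omega+1$ components. A component has at most one marked neighbor above it. It also has at most one below it, since the lowest common ancestor of two such neighbors would lie in the component.
\end{proof}

\end{document}
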